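\documentclass[reqno,11pt]{article}
\usepackage[a4paper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gram}{Gram}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}

\title{The hard edge of determinantal hypertrees}
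\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cT$ be Kalai's determinantal $2$-dimensional hypertree on $n$ vertices, and let $\theta$ be the survival probability of a Poisson$(2)$ branching process. We prove that the smallest positive eigenvalues of the Laplacian of $\cT$, multiplied by $\theta n^4/12$, converge jointly to the hard edge process of real Gaussian $r\times(r+2)$ matrices. The corresponding eigenvectors are delocalized, and the cycle closed by adding a random triangle to $\cT$ contains a $\theta+o(1)$ fraction of its triangles.

Thus the hypertree has a random matrix scaling limit, although its boundary matrix has only three non-zero entries in each column.
\end{abstract}

\section{Introduction}

The uniform spanning tree of the complete graph has two limits. Locally it is a Poisson$(1)$ branching process conditioned to survive \cite{Gr}, and globally it is the continuum random tree \cite{Al}. For its higher dimensional analogue, Kalai's determinantal hypertree \cite{Ka}, the local limit was found by M\'esz\'aros \cite{M1}. Nachmias and Peled \cite{NP} showed that it is shared by a large class of determinantal processes. In this paper we find a global limit of the $2$-dimensional hypertree.

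The local limit grows exponentially in dimension two, so rescaling graph distances is not promising. However, the distances in a tree are encoded by the inverse of its Laplacian, and this operator makes sense in every dimension. It is governed by the few smallest eigenvalues, which the local limit does not see. Our main result (Theorem~\ref{thm:main}) is that these eigenvalues behave like those of a dense Gaussian matrix. The local limit enters only through a constant factor.

\subsection{Setup and main results}

Let $V$ and $U$ be the sets of edges and triangles on the vertex set $[n]$, and put $N=\binom{n-1}2$, so that $|U|=nN/3$. We identify $\R^V$ with the antisymmetric functions on pairs of vertices. Its standard unit vectors are $e_{pq}=-e_{qp}$, and we set $e_{pp}=0$. The boundary of an oriented triangle $u=pqs$ is $b_u=e_{pq}+e_{qs}+e_{sp}$. These vectors are the columns of the $V\times U$ boundary matrix $B$, and they span the $N$-dimensional cycle space
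\[
Z=\Big\{\phi\in\R^V:\ \sum_s\phi(ps)=0\text{ for every }p\Big\}.
\]
A \emph{hypertree} is a set $T\subset U$ such that $(b_u)_{u\in T}$ is a basis of $Z$. The \emph{determinantal hypertree} $\cT$ is the determinantal process on $U$ whose kernel is the projection $\frac1nB^TB$. Equivalently, $\P(\cT=T)$ is proportional to $|H_1(T;\mathbb Z)|^2$, see \cite{Ka,Ly2}. Its Laplacian
\[
\Delta=\sum_{u\in\cT}b_ub_u^T
\]
is invertible on $Z$, and we denote its eigenvalues there by $0<\lambda_1\le\dots\le\lambda_N$.

To describe the limit, let $W_r=GG^T$, where $G$ is an $r\times(r+2)$ matrix of independent standard real Gaussians. As $r\to\infty$, the smallest eigenvalues of $rW_r$ converge jointly in distribution to a sequence $0<\Lambda_1<\Lambda_2<\cdots$. Up to normalization, this is the hard edge process with parameters $\beta=1$ and $a=2$ of Ram\'irez and Rider \cite{RR}. Finally, let $\theta=0.7968\ldots$ be the positive solution of $\theta=1-e^{-2\theta}$.

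\begin{theorem}\label{thm:main}
For every fixed $k\ge1$,
\[
\frac{\theta n^4}{12}\,(\lambda_1,\dots,\lambda_k)\longrightarrow(\Lambda_1,\dots,\Lambda_k)
\]
in distribution as $n\to\infty$.
\end{theorem}

Adding a random edge to the uniform spanning tree of $K_n$ closes a cycle whose length is of order $\sqrt n$. For a triangle $u\notin\cT$, the \emph{fundamental cycle} of $u$ is the unique linear dependency among the boundaries of $\cT\cup\{u\}$ in which $u$ has coefficient $1$. We show that it is macroscopic.

\begin{theorem}\label{thm:deloc}
For every $k\ge1$ and $\delta>0$ there is $K$ such that, for all large $n$, the following hold with probability at least $1-\delta$.
\begin{enumerate}[(1)]
\item Every unit eigenvector $\varphi$ of $\lambda_k$ satisfies $\sum_{a\in V:\,|\varphi(a)|>K/n}\varphi(a)^2\le\delta$.
\item The fundamental cycle of a uniformly chosen triangle $u\notin\cT$ has between $(\theta-\delta)N$ and $(\theta+\delta)N$ non-zero coefficients, and all but $\delta N$ of them have absolute value in $[1/K,K]$.
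\end{enumerate}
\end{theorem}

We expect the same behavior in every dimension $d\ge2$, with the factor $\theta_d\binom{n-1}d^2/(d+1)$, where $\theta_d=1-e^{-d\theta_d}$. We prove it only for $d=2$. The main use of this restriction is in Section~\ref{sec:link}, where the link of a vertex is a graph.

\subsection{Earlier work and outline of the proof}

The closest earlier result is due to M\'esz\'aros \cite{M2}. In determining the growth rate of $|H_1(\cT;\mathbb Z)|$, he bounded the expected elementary symmetric functions of the numbers $1/\lambda_i$. His estimate shows that $n^4\lambda_1$ is bounded away from zero in probability. We are not aware of an earlier upper bound of the same order. M\'esz\'aros and Peled \cite{MP} coupled $\cT$ with the $1$-out complex of \cite{LP2} so that the two differ in $o(N)$ triangles. This determines local statistics but not $\lambda_1$. Theorem~\ref{thm:main} can be viewed as a real counterpart of the Cohen--Lenstra statistics for the torsion of $\cT$, which compare its boundary matrix with a random $p$-adic matrix, see \cite{KN,CL}.

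Deleting a triangle $f$ from $\cT$ creates a null vector $\phi_f$, and $\Delta^{-1}=\sum_f\phi_f\phi_f^T$. By the local limit, for a $1-\theta$ fraction of the triangles this vector comes from a cocycle of bounded support. The first half of the proof shows that almost all the other vectors $\phi_f$ are spread over the whole complex. We delete each triangle with probability $\eps$ and measure the fraction $\psi$ of the null space that is spread out. Resampling the triangles at one edge gives, approximately, $\psi\ge1-e^{-2\psi}$. Hence $\psi$ cannot cross the interval $(0,\theta)$ as $\eps$ decreases. This inequality requires control of null vectors on the edges around a vertex. The control is trivial when $\eps\gg1/n$. The conclusion in that range implies an expansion property of vertex links, which in turn gives the control for all $\eps\gg1/N$.

The second half finds Gaussian randomness inside $\cT$. The hypertree contains a positive density of long fans of triangles whose inner edges lie in no other triangle. Such a fan acts as a single column with many non-zero entries, so resampling it gives an almost Gaussian vector. Many fans together rotate the null space at random, and this determines the joint law of the vectors $\phi_f$ for typical triangles.

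Several ingredients are borrowed. Reading the small singular values from a random sample of rows of the inverse is an idea of Tao and Vu \cite{TV}. The resampling inequality is a form of the recursion for null spaces used in \cite{BLS,LP1}. Descending through the scales by continuity, and exploiting a small Gaussian component, are standard strategies in random matrix theory \cite{EY}. The determinantal structure of links was studied by Vander Werf \cite{VW}. We also use the perceptron algorithm \cite{No} as a sample compression scheme \cite{LW}, and the Gaussian behavior of random projections \cite{DF}.

\subsection{Notation and determinantal facts}\label{sec:facts}

We write \emph{whp} for ``with probability tending to $1$ as $n\to\infty$'', and $C$ for absolute constants. The following facts are standard, see \cite{Ly1,HKPV}. Let $A$ be a determinantal set with symmetric kernel $\cK$. The number of points of $A$ in a given set is distributed as a sum of independent Bernoulli variables. For every set $S$ and every diagonal matrix $h$ with entries $h_s\in[0,1]$,
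\begin{equation}\label{eq:neg}
\P(S\subset A)\le\prod_{s\in S}\cK(s,s),\qquad
\E\prod_{s\in A}(1-h_s)=\det(1-h^{1/2}\cK h^{1/2})\le e^{-\sum_sh_s\cK(s,s)}.
\end{equation}

The \emph{ensemble} of a finite family of vectors $(v_s)$ is the random set $A$ chosen with probability proportional to $\det\Gram(v_s:s\in A)$. Let $L$ be the Gram matrix of the whole family and $\Sigma=\sum_sv_sv_s^T$. The normalizing constant is $\det(1+\Sigma)$, and $A$ is determinantal with kernel $L(1+L)^{-1}$. Moreover, for every vector $\pi$,
\begin{equation}\label{eq:ens}
\P(s\in A)=v_s^T(1+\Sigma)^{-1}v_s,\qquad
\E\operatorname{dist}\big(\pi,\spn(v_s:s\in A)\big)^2=\pi^T(1+\Sigma)^{-1}\pi .
\end{equation}
The second identity follows by adjoining $\pi$ to the family. Biasing $A$ by this squared distance gives the ensemble of the projections of the $v_s$ onto $\pi^\perp$.

Let $P$ be the orthogonal projection onto $Z$. Then $BB^T=nP$, and for $\chi\in\R^V$,
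\begin{equation}\label{eq:gauge}
\|\chi-P\chi\|^2=\frac1n\sum_p\Big(\sum_s\chi(ps)\Big)^2\le\frac{2|\supp\chi|}n\|\chi\|^2 .
\end{equation}
We abbreviate $\phi(u)=\ip\phi{b_u}$. For $I\subset U$ let
\[
H(I)=\{\phi\in Z:\ \phi(u)=0\text{ for all }u\in I\},
\]
and let $\Pi_I$ be the orthogonal projection onto $H(I)$. Let $(\phi_f)_{f\in\cT}$ be the basis of $Z$ dual to $(b_f)_{f\in\cT}$. Then $H(\cT\setminus F)=\spn(\phi_f:f\in F)$, and the coefficient of $f$ in the fundamental cycle of $u$ is $-\phi_f(u)$.

We delete triangles in two ways. Give the triangles of $\cT$ independent uniform labels in $[0,1]$, and let $\cT_\eps$ consist of those with label above $\eps$. Then $\dim H(\cT_\eps)$ is Binomial$(N,\eps)$ and
\[
\P(\cT_\eps=I)=(1-\eps)^{|I|}\eps^{N-|I|}n^{-|I|}\det\Gram(b_u:u\in I).
\]
Hence, for $S\subset U$ and conditionally on $\cT_\eps\setminus S=I$,
\begin{equation}\label{eq:gibbs}
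\cT_\eps\cap S\ \text{ is the ensemble of the vectors }\ \sqrt{\tfrac{1-\eps}{\eps n}}\;\Pi_Ib_u,\quad u\in S.
\end{equation}
Second, let $\cT^{(m)}$ be obtained by deleting the $m$ triangles with the smallest labels. For $|I|=N-m$ and $c_1,\dots,c_m\in Z$,
\begin{equation}\label{eq:exchange}
n^{-N}\det\Gram\big((b_u)_{u\in I},c_1,\dots,c_m\big)
=\binom Nmn^{-m}\,\P(\cT^{(m)}=I)\det\Gram(\Pi_Ic_1,\dots,\Pi_Ic_m).
\end{equation}
Given $\cT^{(m)}=I$, the triangle added to form $\cT^{(m-1)}$ is $u$ with probability $\|\Pi_Ib_u\|^2/(nm)$. Since $BB^T=nP$, it follows that
\begin{equation}\label{eq:mart}
\E\big[\Pi_{\cT^{(m-1)}}\mid\cT^{(m)}\big]=\tfrac{m-1}m\,\Pi_{\cT^{(m)}} .
\end{equation}

\section{Proofs}

We first fix the quantities used to measure delocalization. At \emph{scale} $\eps$ we write $\Pi=\Pi_{\cT_\eps}$ and
\[
x_{ps}=\eps^{-1/2}\Pi e_{ps},\qquad X_{ps}=\|x_{ps}\|^2,\qquad \bar X_p=\frac1n\sum_sX_{ps}.
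\]
Note that $\sum_sx_{ps}=0$. The average of $\bar X_p$ over $p$ is $2\dim H(\cT_\eps)/(\eps n^2)$, which is close to $1$ when $\eps N$ is large. For a parameter $t>0$ let
\[
g(x)=x(1-e^{-t/x}),\qquad \psi_p=\frac1n\sum_sg(X_{ps}),\qquad
\bar\psi=\frac1n\sum_p\psi_p,\qquad \rho=\frac1n\sum_pe^{-\psi_p},
\]
with $g(0)=0$. Informally, $\bar\psi$ is the fraction of the null space carried by the edges with $X_{ps}\lesssim t$.

The function $g$ is increasing, concave and $1$-Lipschitz, and $\frac12\min(x,t)\le g(x)\le\min(x,t)$. The function $v\mapsto g(\|v\|^2)$ is $C\sqrt t$-Lipschitz. Also,
\begin{equation}\label{eq:add}
g(x)+g(y)-g(x+y)\le Cg(x)g(y)/t .
\end{equation}
Indeed, for $y\le x$ the left side is at most $t$, and at most $y(1-g'(2x))\le Cy\min(1,x/t)$.

\subsection{Resampling at an edge}

Fix a scale $\eps$ and an edge $w=pq$. Let $U_w$ be the set of triangles containing $w$, which we index by their third vertex, and let $\deg w=|\cT\cap U_w|$. Put
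\[
\cT'=\cT_\eps\setminus U_w,\qquad A=\cT_\eps\cap U_w,\qquad x'_a=\eps^{-1/2}\Pi_{\cT'}e_a .
\]

\begin{definition}
The edge $w$ is {\bf $\delta$-regular} if there is a set $S\subset[n]\setminus\{p,q\}$ with $|S|\ge(1-\delta)n$ such that, for both $o\in\{p,q\}$, the vectors $\tilde x_{os}=x'_{os}-|S|^{-1}\sum_{s'\in S}x'_{os'}$ satisfy
\[
\max_{s\in S}\|\tilde x_{os}\|\le\delta^{-1}\qquad\text{and}\qquad
\Big\|\frac1n\sum_{s\in S}\tilde x_{os}\tilde x_{os}^T\Big\|\le\delta^4 .
\]
It is {\bf $\delta$-flat} if, for every unit vector $\phi\in H(\cT')$ and both $o\in\{p,q\}$, all but at most $\delta n$ of the values $\phi(os)$, $s\in[n]$, lie in one interval of length $\delta\sqrt\eps$.
\end{definition}

Both properties depend only on $\cT'$. For a regular edge we choose $S$ as a function of $\cT'$.

\begin{claim}\label{clm:flat}
Let $\delta$ be small enough. If $w$ is $\delta^7$-flat and $\bar X_p$, $\bar X_q$ and $\deg w$ are at most $\delta^{-1/2}$, then $w$ is $\delta$-regular for all large $n$.
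\end{claim}

\begin{proof}
Let $\phi_1,\dots,\phi_{|A|}$ be an orthonormal basis of $H(\cT')\ominus H(\cT_\eps)$. Then $x'_{os}=x_{os}+\eps^{-1/2}\sum_i\phi_i(os)\phi_i$. Discard $p$, $q$, the vertices that are exceptional in the flatness of some $\phi_i$, and the vertices $s$ with $\max(X_{ps},X_{qs})>\delta^{-2}/9$. At most $\delta n$ vertices are discarded. On the remaining set $S$ the vectors $x'_{os}$ have diameter at most $\frac23\delta^{-1}+\delta^{7-1/4}\le\delta^{-1}$. For a unit vector $\phi\in H(\cT')$, flatness then gives $\frac1n\sum_{s\in S}\ip\phi{\tilde x_{os}}^2\le\delta^{14}+\delta^7\delta^{-2}\le\delta^4$.
\end{proof}

Let $\beta_s=x'_{pq}+x'_{qs}-x'_{ps}$. For a regular edge define
\[
\pi=\frac1{|S|}\sum_{s\in S}\beta_s,\qquad z_s=\beta_s-\pi=\tilde x_{qs}-\tilde x_{ps},\qquad
\tau'=\frac1n\sum_{s\in S}g(\|z_s\|^2).
\]

\begin{lemma}\label{lem:cavity}
We always have $\E[X_{pq}\mid\cT']\le1$. If $w$ is $\delta$-regular, then
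\[
\E\big[g(\|\Pi\pi\|^2)\mid\cT'\big]\ge1-e^{-(1-\eps)\tau'}-4\delta\big(t+1+\E[\,|A|\mid\cT']\big).
\]
\end{lemma}

\begin{proof}
Condition on $\cT'$ and put $\lambda=(1-\eps)/n$. By \eqref{eq:gibbs}, $A$ is the ensemble of the vectors $\sqrt\lambda\beta_s$. For $v\in H(\cT')$, the norm $\|\Pi v\|$ is the distance from $v$ to $\spn(\beta_s:s\in A)$. The vector $e=Pe_{pq}$ lies in $H(\cT')$, and
\[
\ip{\beta_s}e=\eps^{-1/2},\qquad\sum_s\beta_s=\eps^{-1/2}ne .
\]
So $e$ is an eigenvector of $1+\Sigma=1+\lambda\sum_s\beta_s\beta_s^T$ with eigenvalue $1/\eps$. By \eqref{eq:ens}, $\E X_{pq}=\|e\|^2\le1$, and $X:=\|\Pi\pi\|^2$ satisfies $\E X\ge\eps\ip\pi e^2/\|e\|^2\ge1$.

Let $\hat\P$ be the law of $A$ biased by $X$. Then $\E g(X)\ge1-\hat\E e^{-t/X}$. Under $\hat\P$, the set $A$ is the ensemble of the projections of $\sqrt\lambda z_s$ onto $\pi^\perp$. Let $\bar\Sigma$ be the compression of $\Sigma$ to $\pi^\perp$. By \eqref{eq:ens},
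\begin{equation}\label{eq:marg}
\hat\P(s\in A)=\lambda\big(\|z_s\|^2-z_s^TQz_s\big),\qquad
Q=\frac{\pi\pi^T}{\|\pi\|^2}+\bar\Sigma(1+\bar\Sigma)^{-1}\succeq0 .
\end{equation}
By interlacing, $\Tr Q\le1+\E|A|$.

The vector $\phi=\Pi\pi/X$ has $\|\phi\|^2=1/X$, and $\ip\phi{z_s}=-1$ for $s\in A$. Expanding $\big\|\phi+\sum_{s\in A\cap S}z_s/\|z_s\|^2\big\|^2\ge0$ gives
\[
\frac1X\ge\sum_{s\in A\cap S}\frac1{\|z_s\|^2}-\sum_{\substack{s,s'\in A\cap S\\ s\ne s'}}\frac{|\ip{z_s}{z_{s'}}|}{\|z_s\|^2\|z_{s'}\|^2}.
\]
The operator $\frac1n\sum_{s\in S}z_sz_s^T$ has norm at most $4\delta^4$ and trace at most $4\delta^{-2}$, so its Hilbert--Schmidt norm is at most $4\delta$. By \eqref{eq:neg}, \eqref{eq:marg} and Cauchy--Schwarz, the last sum has $\hat\P$-expectation at most $4\delta$. Applying \eqref{eq:neg} with $h_s=(1-e^{-t/\|z_s\|^2})\mathbf 1_{s\in S}$, we obtain
\[
\hat\E e^{-t/X}\le\exp\Big(-\sum_{s\in S}h_s\hat\P(s\in A)\Big)+4t\delta
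\le e^{-(1-\eps)\tau'}+4\delta^4\Tr Q+4t\delta .\qedhere
\]
\end{proof}

\subsection{Descending through the scales}

Call a sequence $\eps(n)\to0$ {\bf admissible} if $\eps(n)N\to\infty$ and, for every $\delta>0$, a given edge is whp $\delta$-flat at all scales $\eps\ge\eps(n)$ simultaneously. A unit vector has at most $\delta n$ entries exceeding $(\delta n)^{-1/2}$ in absolute value. Therefore
\begin{equation}\label{eq:trivial}
\text{every edge is $\delta$-flat at every scale }\eps\ge4/(\delta^3n).
\end{equation}
In particular, every sequence $\eps(n)\to0$ with $n\eps(n)\to\infty$ is admissible. The main result of this section is the following.

\begin{proposition}\label{prop:scales}
Let $\eps(n)$ be admissible and let $p,q,s$ be distinct vertices. At scale $\eps(n)$ the following hold.
\begin{enumerate}[(1)]
\item For every $\delta>0$ there is $t$, depending only on $\delta$, such that $\bar\psi\ge\theta-\delta$ whp.
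\item $\limsup_n\P(X_{pq}\le t)\le Ct$ for every $t>0$.
\item $\ip{x_{ps}}{x_{qs}}\to0$ in probability.
\end{enumerate}
\end{proposition}

The number of scales is unbounded, so we cannot add up an error at each of them. Instead we weight the scales by the progress that $\bar\psi$ makes there. Fix $t$. Let $\frac12\ge\eps_0>\eps_1>\dots>\eps_{i_*}=\eps(n)$ be a geometric progression whose ratio does not depend on $n$. By the Chernoff bound, whp
\begin{equation}\label{eq:dim}
\dim H(\cT_{\eps_i})=(1+o(1))\eps_iN\quad\text{uniformly in }i .
\end{equation}
A system of \emph{weights} consists of functions $h_i\ge0$ of $(\bar\psi(\eps_0),\dots,\bar\psi(\eps_i))$ such that $\sum_ih_i\le1$ identically and the $h_i$ are Lipschitz in the supremum norm, uniformly in $i$ and $n$. For a quantity $Y$ depending on the scale and on up to three vertices, write
\[
\Q[Y]=\sum_i\E\big[h_i\,Y(\eps_i,p,q,s)\big],
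\]
where $p,q,s$ are uniformly chosen distinct vertices, independent of everything else. Put $\tau_{pq}=\frac1n\sum_sg(X_{ps}+X_{qs})$.

\begin{lemma}\label{lem:weights}
Let $\eps(n)$ be admissible. For every system of weights and every fixed bounded Lipschitz function $F\ge0$,
\begin{align}
&\Q\big[\min(1,|\ip{x_{ps}}{x_{qs}}|)\big]=o(1),\label{eq:orth}\\
&\Q\big[F(\psi_p,\rho)\,(g(X_{pq})-1)\big]\le o(1),\label{eq:upper}\\
&\Q\big[F(\psi_p,\rho)\,\big(g(X_{pq})-1+e^{-(1-\eps)\tau_{pq}}\big)\big]\ge-o(1).\label{eq:lower}
\end{align}
\end{lemma}

\begin{proof}
Fix a small $\delta$, and let $\mathcal R$ be the event that $w=pq$ is $\delta$-regular. The average degree of an edge is at most $3$. By \eqref{eq:dim}, Markov's inequality, admissibility and Claim~\ref{clm:flat}, we have $\Q[\mathbf 1_{\mathcal R^c}]\le C\sqrt\delta+o(1)$. Call $Y$ \emph{negligible} if $\Q[\min(1,|Y|)\mathbf 1_{\mathcal R}]\to0$ when $n\to\infty$ and then $\delta\to0$.

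On $\mathcal R$, put $c_o=|S|^{-1}\sum_{s\in S}x_{os}$ for $o\in\{p,q\}$. Since $\sum_sx_{os}=0$, Cauchy--Schwarz gives $\|c_o\|\le2(\delta\bar X_o)^{1/2}$, which is negligible. We have
\begin{equation}\label{eq:proj}
\Pi\tilde x_{os}=x_{os}-c_o,\qquad\Pi\pi=x_{pq}+c_q-c_p .
\end{equation}
Regularity gives $n^{-2}\sum_{s,s'\in S}\ip{\Pi\tilde x_{ps}}{\Pi\tilde x_{ps'}}^2\le\delta^2$. By \eqref{eq:proj}, the inner product of the vectors $x_{ps}$ and $x_{ps'}$ of two random edges at $p$ is then negligible. After renaming the vertices, this is \eqref{eq:orth}.

Next we replace $h_i$, $\rho$ and $\psi_p$ by quantities that do not depend on the triangles at $w$. Define $h_i'$ and $\rho'$ by using $\|x'_a\|^2$ in place of $X_a$ at every scale. Since $\|x'_a\|^2\ge X_a$ and $\sum_a(\|x'_a\|^2-X_a)\le\deg w/\eps$, both $\sum_i|h_i-h_i'|$ and $|\rho-\rho'|$ are $O(\deg w/(\eps(n)N))$. They therefore tend to $0$ in $L^1$. On $\mathcal R$ put $\psi_p'=\frac1n\sum_{s\in S}g(\|\tilde x_{ps}\|^2)$. The projection $\Pi_{\cT'}-\Pi$ has rank $|A|$, so
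\[
\frac1n\sum_{s\in S}\big(\|\tilde x_{ps}\|^2-\|\Pi\tilde x_{ps}\|^2\big)\le\delta^4\deg w .
\]
Together with \eqref{eq:proj}, this shows that $\psi_p-\psi'_p$ is negligible.

The variable $h_i'F(\psi_p',\rho')\mathbf 1_{\mathcal R}$ is a function of $\cT'=\cT_{\eps_i}\setminus U_w$ and of the labels on $\cT'$. Given $\cT'$, these labels are independent of $A$. We may therefore multiply the inequalities of Lemma~\ref{lem:cavity} by this variable, take expectations and sum over $i$. Since $\sum_ih_i'\le1$ and $|A|\le\deg w$, the error terms contribute $O(\delta)$. As $g(x)\le x$, the first inequality gives \eqref{eq:upper}.

For \eqref{eq:lower}, note that $g(\|\Pi\pi\|^2)-g(X_{pq})$ is negligible by \eqref{eq:proj}. Also $\|z_s\|\ge\|\Pi z_s\|=\|x_{qs}-x_{ps}-c_q+c_p\|$, so $(\tau_{pq}-\tau')^+$ is negligible by \eqref{eq:orth}. Letting $\delta\to0$ completes the proof.
\end{proof}

\begin{claim}\label{clm:gap}
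For every $\delta>0$ there is $\eta>0$ with the following property. If $\Psi\ge0$ is a random variable with $\theta/2\le\E\Psi\le\theta-\delta/2$, and $\rho=\E e^{-\Psi}$, then
\[
\E(\Psi-1)^++\E(1-\rho e^{-\Psi}-\Psi)^+\ge\eta .
\]
\end{claim}

\begin{proof}
Otherwise, a weak limit of counterexamples gives $\Psi\in[0,1]$ with mean in the same range and $\Psi\ge1-\rho e^{-\Psi}$ almost surely. Its essential infimum $a$ satisfies $a\ge1-\rho e^{-a}\ge1-e^{-2a}$, so $a\ge\theta$ or $a=0$. In the second case $\rho=1$, and hence $\Psi=0$. Both cases contradict the bounds on the mean.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scales}]
Item (3) is \eqref{eq:orth} with the single weight $h_{i_*}=1$.

For (1), assume $\delta<\theta/4$ and let $t$ be large. Take the progression with ratio $1+\delta/10$ and $\eps_0\in[5/t,10/t]$. At scale $\eps_0$ we have $X_a\le t/5$, so whp $\bar\psi(\eps_0)\ge1-e^{-5}-o(1)>\theta$. The diagonal entries of $\Pi_{\cT_\eps}$ increase with $\eps$. Thus \eqref{eq:dim} implies that whp
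\begin{equation}\label{eq:steps}
|\bar\psi(\eps_i)-\bar\psi(\eps_{i-1})|\le\delta/2\quad\text{for all }i .
\end{equation}
Let $\kappa$ be a non-decreasing Lipschitz function equal to $0$ below $\theta-\delta$ and to $1$ above $\theta-\delta/2$. We use the weights $h_0=0$ and
\[
h_i=\kappa\Big(\min_{l<i}\bar\psi(\eps_l)\Big)-\kappa\Big(\min_{l\le i}\bar\psi(\eps_l)\Big).
\]
Then $\P(\bar\psi(\eps(n))<\theta-\delta)\le\Q[1]+o(1)$. On \eqref{eq:steps}, if $h_i>0$ then $\theta/2\le\bar\psi(\eps_i)\le\theta-\delta/2$.

Apply \eqref{eq:upper} with $F=(\psi_p-1)^+$, recalling that $\psi_p\le t$. Averaging over $q$ gives $\Q[F^2]\to0$, so $\Q[(\psi_p-1)^+]\to0$. By \eqref{eq:add} and $\eps\le10/t$,
\[
e^{-(1-\eps)\tau_{pq}}\le e^{-\psi_p-\psi_q}+\frac{10}t+\frac C{tn}\sum_sg(X_{ps})g(X_{qs}).
\]
The average over $q$ of the last term is
\[
\frac C{tn}\sum_sg(X_{ps})\psi_s\le\frac Ct\psi_p+\frac Cn\sum_s(\psi_s-1)^+ .
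\]
Hence, for a suitable absolute constant $C_1$, applying \eqref{eq:lower} with $F=(1-\rho e^{-\psi_p}-\psi_p-C_1/t)^+$ gives $\Q[F^2]\to0$. Choose $t\ge2C_1/\eta$ with $\eta$ from Claim~\ref{clm:gap}, and apply that claim to $\psi_p$ with $p$ uniform. We get
\[
\tfrac\eta2\,\Q[1]\le\Q[(\psi_p-1)^++F]+o(1)\longrightarrow0 .
\]

For (2), we may assume $t\le\theta/4$. Use \eqref{eq:lower} with $h_{i_*}=1$ and $F=1$. Since $\tau_{pq}\le t$, we have $1-e^{-\tau_{pq}}\ge\tau_{pq}-t^2/2$, so
\[
\E\big[g(X_{ps}+X_{qs})-g(X_{ps})\big]\le t^2/2+o(1).
\]
If $X_{ps}\le t<X_{qs}$, this increment is at least $g(2t)-g(t)\ge t/7$. Thus $\P(X_{ps}\le t<X_{qs})\le4t+o(1)$. Let $\alpha_s$ be the fraction of vertices $p$ with $X_{ps}\le t$, and let $\alpha$ be the average of the $\alpha_s$. For a symmetric function of two independent variables, the variance of its mean given one variable is at most half of its variance. Hence
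\[
\frac1n\sum_s\alpha_s(1-\alpha_s)\ge\tfrac12\alpha(1-\alpha),
\]
and $\E\,\alpha(1-\alpha)\le8t+o(1)$. By (1) with $\delta=\theta/2$, whp the fraction of edges with $X_a>\theta/4$ is at least an absolute positive constant. The same is then true of $1-\alpha$, and (2) follows.
\end{proof}

\subsection{Flatness of links}\label{sec:link}

We now use Proposition~\ref{prop:scales} at scales of order $1/n$ to prove flatness far below them. For a unit null vector, the next lemma improves the trivial bound $n^{-1/2}$ to the optimal order $1/n$.

\begin{lemma}\label{lem:link}
Let $\delta,\gamma\in(0,\frac12)$ and let $w=pq$ be an edge. For every sufficiently large $K$ there is $D$ such that, for all large $n$, the following holds with probability at least $1-\gamma$. For every unit vector $\phi\in H(\cT_{K/n}\setminus U_w)$, all but at most $\delta n$ of the values $\phi(ps)$ lie in one interval of length $D/n$.
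\end{lemma}

\begin{proof}
Put $\eps=K/n$ and $n'=n-1$. Let $\cT''$ consist of the triangles of $\cT_\eps$ that avoid $p$, and let $\cL=\{ss':pss'\in\cT_\eps\}$ be the link of $p$. By the Chernoff bound, whp $|\cL|\le2n$ and $\deg w\le\sqrt n$.

\medskip\noindent\emph{Step 1: the law of the link.}
Comparing kernels shows that $\cT''$ is distributed as the hypertree on $n'$ vertices at scale $\eps''=\eps+(1-\eps)/n$. Write $H''$, $\Pi''$ and $X''$ for the objects associated with it on these $n'$ vertices. Let $Q$ be the projection onto the gradients on $K_{n'}$, that is, onto the orthogonal complement of its cycle space.

The map $B_p:e_{ss'}\mapsto b_{pss'}$ satisfies $B_p^TB_p=1+n'Q$, and $B_p^Tb_u=b_u$ for triangles $u$ avoiding $p$. Hence $B_p^T\Pi_{\cT''}B_p=\Pi''+nQ$. By \eqref{eq:gibbs}, given $\cT''$ the graph $\cL$ is determinantal with kernel
\begin{equation}\label{eq:linkkernel}
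\cK=(1-\eps)\Big(Q+\frac{\Pi''}{n\eps''}\Big),\qquad\text{so that}\qquad\cK(a,a)\le\frac{3+X_a''}n .
\end{equation}

Proposition~\ref{prop:scales}(2) applies to all sequences $\eps(n)\to0$ with $n\eps(n)\to\infty$. By Markov's inequality, there is $t=t(\delta,\gamma)>0$ such that, if $K$ and then $n$ are large, with probability at least $1-\gamma/2$
\[
|\{a:X''_a\le t\}|\le\delta n^2/20\qquad\text{and}\qquad\sum_aX''_a\le n^2 .
\]
Fix such a $\cT''$. For a constant $M\ge20/\delta$ chosen below, call an edge $a$ \emph{good} if $X''_a\le M$. All but $n^2/M$ edges are good.

\medskip\noindent\emph{Step 2: the good edges of $\cL$ expand.}
We claim that $M$ and $\eta\in(0,1)$ can be chosen so that whp every vertex set $S$ with $\alpha:=|S|/n'\in[\delta/3,1-\delta/3]$ is joined to its complement by at least $\eta n$ good edges of $\cL$.

Let $F$ be the set of all good edges between $S$ and $S^c$. Then $\sum_{a\in F}X''_a\ge t\delta n^2/10$. Let $\zeta>0$ be small and put $\omega=(1-\zeta)(1-\eps)$. We use twice the inequality $\det(R+E)\le\det(R)\exp\Tr(R^{-1}E)$, valid for $R\succ0$ and $R+E\succeq0$. First, by \eqref{eq:neg} and \eqref{eq:linkkernel},
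\[
\E\,\zeta^{|\cL\cap F|}\le\det\big(1-\tfrac\omega{n'}L_F\big)\,e^{-t\delta n/20},
\]
where $L_F$ is the graph Laplacian of $F$. Second, this determinant exceeds the corresponding one for the complete bipartite graph between $S$ and $S^c$ by a factor of at most $e^{3n/(\zeta M)}$. The latter determinant equals
\[
(1-\omega)\big(1-\omega(1-\alpha)\big)^{|S|-1}(1-\omega\alpha)^{|S^c|-1}
\le\frac C\delta\,e^{4\zeta n}\alpha^{|S|}(1-\alpha)^{|S^c|}
\le\frac C\delta\,e^{4\zeta n}\binom{n'}{|S|}^{-1}.
\]
By Markov's inequality and a union bound over $S$, the claim fails with probability at most
\[
\frac{Cn}\delta\exp\Big(n\Big[\eta\log\frac1\zeta+4\zeta+\frac3{\zeta M}-\frac{t\delta}{20}\Big]\Big).
\]
This tends to $0$ if we choose $\zeta$ small, then $M$ large and $\eta$ small.

\medskip\noindent\emph{Step 3: null vectors are small on most good edges of $\cL$.}
We claim that for a large constant $D_0$, whp every $\phi''\in H''$ with $\|\phi''\|\le1$ satisfies $|\phi''(a)|\le D_0/n$ on all but $\eta n/2$ good edges of $\cL$.

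Suppose that $\phi''$ violates this. Orient the offending edges so that $\phi''(a)>D_0/n$, and put $\sigma=M\eps''$, so that $\|\Pi''e_a\|^2\le\sigma$ for each of them. Start from $v=0$. As long as some offending edge has $v(a)\le\sigma$, add $\Pi''e_a$ to $v$. After $i$ steps we have $\ip v{\phi''}\ge iD_0/n$ and $\|v\|^2\le3i\sigma$. So the procedure stops within $3\sigma n^2/D_0^2$ steps, and this is at most $\eta n/4$ if $D_0$ is large. At the end, every offending edge belongs to
\[
E(v)=\{a:|v(a)|>\sigma\},\qquad\text{and}\qquad|E(v)|\le\|v\|^2/\sigma^2\le9n^2/D_0^2 .
\]
The set $E_0$ of edges used by the procedure leaves at most $4^n$ possibilities for $v$. The link contains $E_0$ and $s=\lceil\eta n/4\rceil$ further good edges of $E(v)$. By \eqref{eq:neg} and \eqref{eq:linkkernel}, the probability that this happens for some $E_0$ and $v$ is at most
\[
e^{(M+3)n}\,4^n\Big(\frac{9e(M+3)n}{D_0^2s}\Big)^s,
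\]
which tends to $0$ when $D_0$ is large.

\medskip\noindent\emph{Step 4: conclusion.}
Let $\phi$ be as in the statement and put $y(s)=\phi(ps)$. Restrict $\phi$ to $K_{n'}$, and let $\phi''$ be the projection of the restriction onto the cycle space. Then $\phi''\in H''$ and $\|\phi''\|\le1$. Since $\sum_{s'\ne p}\phi(ss')=y(s)$, we have $\phi(ss')=\phi''(ss')+(y(s)-y(s'))/n'$. Hence
\[
\phi(pss')=\phi''(ss')+\tfrac n{n'}\big(y(s)-y(s')\big).
\]
The left side vanishes on all but $\deg w$ edges of $\cL$.

Let $y_-$ and $y_+$ be the $\lceil\delta n'/3\rceil$-th smallest and largest values of $y$. By Steps 2 and 3, for each $\tau\in[y_-,y_+)$ the cut $\{y\le\tau\}$ is crossed by at least $\eta n/4$ edges $ss'\in\cL$ with $|y(s)-y(s')|\le D_0/n$. Integrating over $\tau$ gives
\[
(y_+-y_-)\,\eta n/4\le|\cL|\,D_0/n\le2D_0 .
\]
The lemma follows with $D=8D_0/\eta$.
\end{proof}

\begin{corollary}\label{cor:adm}
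Every sequence $\eps(n)\to0$ with $\eps(n)N\to\infty$ is admissible.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:link} to both endpoints of $w$, with $K\ge4/\delta^3$ and $\gamma$ arbitrarily small. Scales above $K/n$ are covered by \eqref{eq:trivial}. For $\eps(n)\le\eps\le K/n$ we have $H(\cT_\eps\setminus U_w)\subset H(\cT_{K/n}\setminus U_w)$, and $D/n\le\delta\sqrt\eps$ for large $n$.
\end{proof}

Since $\eps(n)N$ may grow arbitrarily slowly, the conclusions of Proposition~\ref{prop:scales} hold at scale $J/N$ in the limit $n\to\infty$ followed by $J\to\infty$.

\subsection{Short and long triangles}

Call $f\in\cT$ {\bf short} if $\phi_f=P\chi$ for some $\chi$ with $|\supp\chi|\le\sqrt n$, and {\bf long} otherwise. Call it \emph{very short} if this holds with $|\supp\chi|\le\log n$.

\begin{claim}\label{clm:short}
Whp at least $(1-\theta-o(1))N$ triangles of $\cT$ are very short.
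\end{claim}

\begin{proof}
By \cite[Theorem 1.3]{NP}, see also \cite{M1}, the empirical law of the neighborhoods of edges in the edge--triangle incidence graph of $\cT$ converges in probability to the law of a random tree $\mathbb T_2$. We need the following part of its definition. The root lies in one distinguished triangle $f$ and in Poisson$(2)$ other triangles. Each of the latter has exactly one marked child edge. A marked edge in turn has Poisson$(2)$ child triangles, each with exactly one marked child, and so on. The root and these marked descendants form a Poisson$(2)$ branching process $S$, which is finite with probability $1-\theta$.

Suppose that $S$ is finite. The triangle $f$ meets $S$ only in the root. Every other triangle meeting $S$ contains exactly two of its edges, and these triangles connect $S$ as a tree. So there is $\chi:S\to\{\pm1\}$ with $\chi(f)=1$ that vanishes on all other triangles. Whenever this structure occurs in $\cT$, we have $\phi_f=P\chi$. By \eqref{eq:gauge}, $f$ determines such a $\chi$ with $|S|\le\log n$, and hence determines the root. The claim follows since $|V|=(1+o(1))N$.
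\end{proof}

From now on $m$ is a fixed integer, $H=H(\cT^{(m)})$, and $\Pi$ is the projection onto $H$. Let $H^\circ$ be the span of the vectors of $H$ of the form $P\chi$ with $|\supp\chi|\le\log n$, and let $\Pi^*$ be the projection onto $H\ominus H^\circ$. There is a set $S^\circ$ of at most $m\log n$ edges such that every vector of $H^\circ$ equals $P\chi$ for some $\chi$ supported on $S^\circ$.

\begin{lemma}\label{lem:split}
Let $a$ be a uniform edge and $u$ a uniform triangle, independent of $\cT^{(m)}$.
\begin{enumerate}[(1)]
\item The variables $N\Pi^*(a,a)$ are uniformly integrable as $n$ varies.
\item The fraction of long triangles tends to $\theta$ in probability. Whp, $H^\circ=0$ if and only if all $m$ deleted triangles are long, and in that case $H$ contains no non-zero vector $P\chi$ with $|\supp\chi|\le2\sqrt n$.
\item $\limsup_m\limsup_n\P\big(N\|\Pi b_u\|^2\le\tau m\mid H^\circ=0\big)\le C\tau$ for every $\tau>0$.
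\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\delta>0$ and consider a scale $J/N$ with $J$ large. We have $g(x)\le x\mathbf 1_{x\le K'}+tx/K'$. By Proposition~\ref{prop:scales}(1), if $K'$ is large, then with probability at least $1-\delta$ the edges with $X_a\le K'$ carry at least a $\theta-\delta$ fraction of the trace of $\Pi_{\cT_{J/N}}$, and this trace exceeds $m$. Now add triangles back until $m$ are missing. The diagonal entries decrease, and by \eqref{eq:mart} the expected fraction of the trace on these edges is unchanged. So for $K=K'J$ and large $n$, the set $E_K=\{a:N\Pi(a,a)\le K\}$ satisfies
\[
\E\sum_{a\in E_K}\Pi(a,a)\ge m(\theta-2\delta).
\]
By \eqref{eq:gauge}, the projection onto $H^\circ$ has trace $o(1)$ outside $S^\circ$, and hence trace $o(1)$ on $E_K$. Let $m'\le\dim H^\circ$ be the number of very short deleted triangles. Using Claim~\ref{clm:short},
\[
m(\theta-2\delta)-o(1)\le\E\sum_{a\in E_K}\Pi^*(a,a)\le\E\Tr\Pi^*\le\E[m-m']\le m\theta+o(1).
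\]
Since $\delta$ is arbitrary, this proves (1). It also shows that $\dim H^\circ=m'$ whp, and that the fraction of very short triangles tends to $1-\theta$ in probability.

By (1), whp every set of $2\sqrt n$ edges carries $o(1)$ of the trace of $\Pi^*$. When $H^\circ=0$, this and \eqref{eq:gauge} exclude non-zero vectors $P\chi\in H$ with $|\supp\chi|\le2\sqrt n$. The case $m=1$ then shows that only $o(N)$ triangles are short but not very short. This proves (2).

For (3), take $\eps=m/(2N)$. With probability tending to $1$ as $m\to\infty$, at most $m$ triangles are missing from $\cT_\eps$. We may then include the long ones among them in a uniform set of $m$ long triangles. Let $H_1$ be the span of the dual vectors of this set. By (2), its law is asymptotically that of $H$ given $H^\circ=0$. Whp $H(\cT_\eps)\subset H_0+H_1$, where $H_0$ is spanned by the dual vectors of at most $m$ very short triangles. By (1) and \eqref{eq:gauge} the two spaces are asymptotically orthogonal, and whp $b_u\perp H_0$. Thus whp $\|\Pi_{\cT_\eps}b_u\|$ is at most twice the norm of the projection of $b_u$ onto $H_1$. For $u=pqs$ we have $\|\Pi_{\cT_\eps}b_u\|^2=\eps\|x_{pq}+x_{qs}+x_{sp}\|^2$. So (3) follows from items (2) and (3) of Proposition~\ref{prop:scales}.
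\end{proof}

\subsection{Fans}

Fix $\ell\ge2$. A {\bf fan} is a sequence $\mathsf C=(v,s_0,\dots,s_\ell)$ of vertices. Its triangles are $vs_{i-1}s_i$ for $1\le i\le\ell$, its \emph{spokes} are the edges $vs_1,\dots,vs_{\ell-1}$, and its boundary is
\[
\partial\mathsf C=\sum_{i=1}^\ell b_{vs_{i-1}s_i}=e_{vs_0}+e_{s_0s_1}+\dots+e_{s_{\ell-1}s_\ell}+e_{s_\ell v}.
\]
It is a \emph{fan of $\cT$} if its vertices are distinct, its triangles belong to $\cT$, and no other triangle of $\cT$ contains a spoke. Such a fan is \emph{long} if its first triangle is long. A fan is \emph{open} if each of its spokes lies in exactly one triangle of $\cT^{(m)}$.

Given $\cT^{(m)}$, let $\mu$ be the law of
\[
\frac n{\sqrt{2(\ell+2)}}\,\Pi\,\partial\mathsf C\in H
\]
for a uniform $\mathsf C\in[n]^{\ell+2}$, and let $\mu^{\rm op}$ be its law conditioned on $\mathsf C$ being open. Since $\sum_s\Pi e_{ps}=0$, the $\ell+2$ terms of $\Pi\partial\mathsf C$ are centered and uncorrelated. Hence $\mu$ has identity covariance on $H$. We denote the quadratic Wasserstein distance by $d_2$.

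\begin{lemma}\label{lem:clt}
Fix $m$ and condition on $H^\circ=0$.
\begin{enumerate}[(1)]
\item For fixed $\ell$, the fraction of open fans tends to $e^{-2(\ell-1)}$ and $d_2(\mu,\mu^{\rm op})\to0$, in probability.
\item The $d_2$-distance from $\mu$ to the standard Gaussian law on $H$ tends to $0$ in probability when $n\to\infty$ and then $\ell\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:split}(1) and Markov's inequality, after discarding an event of arbitrarily small probability we may assume that the empirical laws of $N\|\Pi e_a\|^2$ belong to one uniformly integrable family.

We first show that the degrees of any fixed number of distinct edges $w_i$ are asymptotically independent with law $1+\text{Poisson}(2)$. Whp no triangle of $\cT$ contains two of them. Let $R_i=\frac1n\sum b_ub_u^T$, summed over the triangles that contain $w_i$ and none of the other edges. Then $R_i-e_{w_i}e_{w_i}^T$ has trace $2+o(1)$ and Hilbert--Schmidt norm $o(1)$. By \eqref{eq:neg}, the joint generating function of the degrees at $z_i\in(0,1]$ is
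\[
\det\Big(1+\sum_i(z_i-1)R_i\Big)+o(1)\longrightarrow\prod_iz_ie^{2(z_i-1)} .
\]

Let $F$ be the graph of edges that lie in exactly one triangle of $\cT^{(m)}$. It differs in $O(m)$ edges from the same graph for $\cT$. By the previous paragraph, the expected $4$-cycle density of $\mathbf 1_F-e^{-2}$ tends to $0$. Hence its cut norm tends to $0$ in probability \cite{CGW}. No edge of $\partial\mathsf C$ joins the two ends of a spoke. So when we average the indicator that $\mathsf C$ is open against a product of bounded functions of the edges of $\partial\mathsf C$, we may replace the factors $\mathbf 1_F(vs_i)$ one at a time by $e^{-2}$, with error $o(1)$. This gives the fraction of open fans. It also shows that the characteristic functions of $\mu$ and $\mu^{\rm op}$ differ by $o(1)$. Uniform integrability now gives (1).

For (2), omit the last term of $\Pi\partial\mathsf C$. The others are martingale differences when the vertices are revealed in order. They satisfy the Lindeberg condition by uniform integrability. The conditional covariance of each is a function of the preceding vertex alone, so these covariances are independent and obey the law of large numbers. The martingale central limit theorem gives weak convergence, uniformly over our family. Since the covariance of $\mu$ is the identity, the convergence holds in $d_2$.
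\end{proof}

We can now determine the joint law of the dual vectors of typical long triangles.

\begin{proposition}\label{prop:gram}
Fix $r$. Let $f_1,\dots,f_r$ be independent uniform long triangles of $\cT$, and put $\Gamma=\frac3N\Gram(\phi_{f_1},\dots,\phi_{f_r})$. Every sequence $n\to\infty$ has a subsequence along which
\[
\Gamma\longrightarrow\Xi^{1/2}W_r^{-1}\Xi^{1/2}
\]
in distribution, where $\Xi=\operatorname{diag}(\xi_1,\dots,\xi_r)$ is independent of $W_r$. The $\xi_i\ge0$ are conditionally independent given a random law $\nu$, each has conditional law $\nu$, and $\nu$ has mean $1$ almost surely. Moreover, $\E(\xi_1-K)^+\le C/K$ for all $K>0$.
\end{proposition}

\begin{proof}
Fix $j$ and $\ell$, and let $m=r+j$. A \emph{configuration} consists of $r$ triangles $f_i$ and $j$ fans $\mathsf C_i$ whose $n_0=3r+j(\ell+2)$ vertices are all distinct. Write $c_1,\dots,c_m$ for their boundaries, with the triangles first. For a bounded continuous function $\Phi$, let $\mathcal S(\Phi)$ be the expected sum of $\Phi(\frac3N\Gram(\phi_{f_1},\dots,\phi_{f_r}))$ over all configurations of long triangles and long fans of $\cT$.

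\medskip\noindent\emph{Step 1: a switching.}
Suppose that a hypertree $T$ contains a configuration, with its fans being fans of $T$. Delete all triangles of the configuration. For each spoke, add one triangle that contains it and has its third vertex outside the configuration. This can be done in $(n-n_0)^{j(\ell-1)}$ ways, and it produces a set $I$ of $N-m$ triangles for which the fans are open. The set $I$ and the configuration determine $T$. Furthermore,
\begin{equation}\label{eq:switch}
\det\Gram(b_u:u\in T)=\det\Gram\big((b_u)_{u\in I},c_1,\dots,c_m\big).
\end{equation}
To see this, replace the first triangle of each fan on the left by the boundary of the fan. The two families then differ in $j(\ell-1)$ vectors, and all their common vectors vanish on the spokes. In both families, the remaining vectors restricted to the spokes form a square matrix of determinant $\pm1$. This proves \eqref{eq:switch}.

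The switching also relates the dual vectors. Take the vector of $H(I)$ dual to $c_i$ and change its values on the spokes so that it vanishes on all fan triangles but the first ones. After applying $P$, we get the dual vector in $T$ of the corresponding triangle, or of the first triangle of the corresponding fan.

By \eqref{eq:exchange} and \eqref{eq:switch}, $\mathcal S(\Phi)$ can be written as a sum over pairs of $I=\cT^{(m)}$ and a configuration with open fans, with weight
\begin{equation}\label{eq:weight}
(n-n_0)^{-j(\ell-1)}\binom Nmn^{-m}\,\P(\cT^{(m)}=I)\det\Gram(\Pi c_1,\dots,\Pi c_m).
\end{equation}
Here the triangles of $I$ at the spokes must have their third vertex outside the configuration, and the configuration must be long in the resulting $T$.

\medskip\noindent\emph{Step 2: evaluating the sum.}
Given $I$, choose $r$ uniform triangles and $j$ uniform fans independently. Put $y_i=\sqrt{N/3}\,\Pi c_i$ for $i\le r$, and $y_i=n(2\ell+4)^{-1/2}\Pi c_i$ for $i>r$. Each $y_i$ satisfies $\E y_iy_i^T=1$ on $H$. Therefore $\det\Gram(y_1,\dots,y_m)/m!$ is a probability density given $I$, and under it each $y_i$ is biased by $\|y_i\|^2/m$. Up to the constraints, \eqref{eq:weight} is proportional to this biased law.

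Under the biased law, at least $\dim H^\circ$ of the boundaries $c_i$ meet $S^\circ$. By Lemma~\ref{lem:split}(1), the expected excess over $\dim H^\circ$ is $o(1)$. So whp exactly $\dim H^\circ$ of them meet $S^\circ$, and then their dual vectors lie in $H^\circ$. By Step 1, the corresponding triangles or fans are not long. Conversely, if $H^\circ=0$ then whp all of them are long, by Lemma~\ref{lem:split}(2). We may thus replace the condition of being long by the event $H^\circ=0$, whose probability tends to $\theta^m$.

On this event the density is uniformly integrable. The constraints on distinct vertices and third vertices fail with probability $O(1/n)$, so they may be dropped. All edges $a$ of the fan triangles have $\Pi(a,a)=o(1)$ whp, so the changes on the spokes alter each dual vector by an $o(1)$ fraction of its norm. Let $\Gamma(y)$ be the inverse of the Gram matrix of the projections of $y_1,\dots,y_r$ onto $H\ominus\spn(y_{r+1},\dots,y_m)$. The function $\det\Gram(y)\Phi(\Gamma(y))$, set to $0$ when the determinant vanishes, is continuous and is $O(\prod_i\|y_i\|^2)$. Applying Lemma~\ref{lem:clt}(1) and collecting the factors in \eqref{eq:weight}, we get
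\begin{equation}\label{eq:S}
\mathcal S(\Phi)=(\theta N)^m\kappa^j\Big(\E\Big[\frac{\det\Gram(y)}{m!}\,\Phi(\Gamma(y))\Bigm|H^\circ=0\Big]+o(1)\Big),
\end{equation}
where $\kappa=2(\ell+2)e^{-2(\ell-1)}$. The same computation is valid for $r=0$.

\medskip\noindent\emph{Step 3: selecting fans does not bias $\cT$.}
Let $Y$ be the number of long fans of $\cT$. A fan of $\cT$ is determined by any one of its triangles, together with the position and the vertex order of that triangle. Hence $Y\le6N$. Whp every vertex lies in at most $2n$ triangles of $\cT$, and so in $O(n)$ fans of $\cT$. Thus the requirement of distinct vertices excludes only $o(N^m)$ tuples. By \eqref{eq:S} with $r=0$, $\Phi=1$ and $j=1,2$, we have $Y/N\to\theta\kappa$ in probability. It follows that $\mathcal S(\Phi)=(\theta N)^m\kappa^j(\E\Phi(\Gamma)+o(1))$. So $\E\Phi(\Gamma)$ equals the expectation in \eqref{eq:S} up to $o(1)$.

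\medskip\noindent\emph{Step 4: the Gaussian limit.}
The quantity $\E\Phi(\Gamma)$ depends on neither $\ell$ nor $j$. By Lemma~\ref{lem:clt}(2), letting $\ell\to\infty$ allows us to replace $y_{r+1},\dots,y_m$ by standard Gaussian vectors. Their span is uniformly distributed and independent of their Gram determinant, which has mean $m!/r!$. Let a bar denote projection onto an independent uniform $r$-dimensional subspace of $H$. For every fixed $m>r$ we obtain
\begin{equation}\label{eq:haar}
\E\Phi(\Gamma)=\E\Big[\frac{\det\Gram(\bar y_1,\dots,\bar y_r)}{r!}\,\Phi\big(\Gram(\bar y_1,\dots,\bar y_r)^{-1}\big)\Bigm|H^\circ=0\Big]+o(1).
\end{equation}

Write $y_i=(m/\xi_i)^{1/2}\omega_i$ with $\|\omega_i\|=1$. The determinant in \eqref{eq:haar} equals
\[
\det\Gram(\sqrt m\,\bar\omega_1,\dots,\sqrt m\,\bar\omega_r)\prod_{i\le r}\frac{\|y_i\|^2}m .
\]
We absorb the product by biasing each $y_i$ by $\|y_i\|^2/m$. Given $I$, the $y_i$ remain independent. They now satisfy $\E\,\omega_i\omega_i^T=1/m$ on $H$, so $\E\ip{\omega_i}{\omega_l}^2=1/m$ for $i\ne l$. Thus the $\omega_i$ are asymptotically orthonormal as $m\to\infty$, uniformly in $n$. Given the $y_i$, the vectors $\sqrt m\,\bar\omega_i$ therefore approach independent standard Gaussian vectors in $\R^r$, and their moments are bounded. The Gram matrix of such Gaussian vectors, biased by its determinant, has the law of $W_r$, as one sees from the Wishart density. Hence
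\[
\lim_{m\to\infty}\limsup_{n\to\infty}\big|\E\Phi(\Gamma)-\E\Phi(\Xi^{1/2}W_r^{-1}\Xi^{1/2})\big|=0,
\]
where $W_r$ is independent of $\Xi$, and given $I$ the $\xi_i$ are independent with a common law $\nu_{m,n}$.

By the definition of the bias, $\int_{[0,K]}\xi\,d\nu_{m,n}$ is the fraction of triangles $u$ with $N\|\Pi b_u\|^2\ge3m/K$. So $\nu_{m,n}$ has mean at most $1$, and these random laws are tight. Pass to subsequences in $n$ and then in $m$ along which they converge in distribution to some $\nu$. By Lemma~\ref{lem:split}(3), $\E\int\min(\xi,K)\,d\nu\ge1-C/K$. This gives both assertions about $\nu$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We use a weak law of large numbers that follows by truncation. If $Y_1,\dots,Y_r$ are conditionally independent random matrices with conditional means $\bar Y_i$, then in the Hilbert--Schmidt norm
\begin{equation}\label{eq:lln}
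\E\Big\|\frac1r\sum_i(Y_i-\bar Y_i)\Big\|\le\frac K{\sqrt r}+2\max_i\E\big[\|Y_i\|;\|Y_i\|>K\big].
\end{equation}
We also recall that $1/(W_r^{-1})_{ii}$ has the $\chi^2_3$ distribution, so that $\E(W_r^{-1})_{ii}=1$.

Let $f$ be a uniform triangle of $\cT$, let $\phi$ be a unit vector spanning $H(\cT\setminus\{f\})$, and let $u$ be an independent uniform triangle. Then $\|\phi_f\|^2=1/\phi(f)^2$. By \eqref{eq:exchange}, for every event $\mathcal E$ determined by $\cT\setminus\{f\}$ and every $K$,
\begin{equation}\label{eq:first}
\E\Big[\tfrac3N\|\phi_f\|^2;\ \|\phi_f\|^2\le KN,\ \mathcal E\Big]=\P\big(N\phi(u)^2\ge1/K,\ \mathcal E\big).
\end{equation}
Whether $f$ is short is such an event. If $f$ is short, then $\phi(u)\ne0$ for at most $n^{3/2}$ triangles $u$. Letting $K\to\infty$ in \eqref{eq:first}, we find
\begin{equation}\label{eq:means}
\E\big[\tfrac3N\|\phi_f\|^2;\ f\text{ short}\big]=o(1),\qquad
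\E\big[\tfrac3N\|\phi_f\|^2\mid f\text{ long}\big]\le1 .
\end{equation}
By Proposition~\ref{prop:gram} with $r=1$, every subsequential limit of the law of $\frac3N\|\phi_f\|^2$, given that $f$ is long, has mean exactly $1$. Together with \eqref{eq:means}, this shows that these laws are uniformly integrable.

Now consider
\[
R=\frac3{\theta N^2}\Delta^{-1}=\frac3{\theta N^2}\sum_{f\in\cT}\phi_f\phi_f^T,\qquad
R_r=\frac3{rN}\sum_{i=1}^r\phi_{f_i}\phi_{f_i}^T,
\]
where the $f_i$ are independent uniform long triangles. By \eqref{eq:means}, the short triangles contribute $o(1)$ to the trace of $R$ in probability. There are $(\theta+o(1))N$ long triangles whp. Applying \eqref{eq:lln} given $\cT$, on the event that there are at least $\theta N/2$ long triangles, we obtain
\begin{equation}\label{eq:sample}
\|R-R_r\|\to0\quad\text{in probability, when $n\to\infty$ and then $r\to\infty$.}
\end{equation}

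The non-zero eigenvalues of $R_r$ are those of $\Gamma/r$. By Proposition~\ref{prop:gram}, along subsequences they converge in distribution to the eigenvalues of
\[
(rW_r)^{-1/2}\,\Xi\,(rW_r)^{-1/2}=\frac1r\sum_{i=1}^r\xi_iv_iv_i^T,
\]
where $v_i$ is the $i$-th column of $W_r^{-1/2}$. Given $W_r$ and $\nu$, the terms $\xi_iv_iv_i^T$ are independent with means $v_iv_i^T$. Their norms $\xi_i(W_r^{-1})_{ii}$ are uniformly integrable, uniformly in $r$ and in the subsequence. By \eqref{eq:lln}, this matrix differs from $(rW_r)^{-1}$ by $o(1)$ in probability as $r\to\infty$.

By Weyl's inequality, the $k$ largest eigenvalues of $R$ therefore converge in distribution to $1/\Lambda_1,\dots,1/\Lambda_k$. These eigenvalues are $3/(\theta N^2\lambda_i)$, and $N^2/3=(1+o(1))n^4/12$. \qed

\subsection{Proof of Theorem~\ref{thm:deloc}}

Let $\varphi$ be a unit eigenvector of $\lambda_k$. The corresponding eigenvalue of $R$ is bounded away from zero in probability. By \eqref{eq:sample}, for large fixed $r$ and with probability close to $1$, the vector $\varphi$ is close to a unit vector of $\spn(\phi_{f_1},\dots,\phi_{f_r})$. By items (1) and (2) of Lemma~\ref{lem:split}, if $K$ is large then, with probability close to $1$, every set of at most $n^2/K^2$ edges carries only a small part of the trace of the projection onto this span. The set $\{a:|\varphi(a)|>K/n\}$ has at most this size. This proves (1).

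For (2), let $f$, $\phi$ and $u$ be as in \eqref{eq:first}. Whp $u\notin\cT$, and then the coefficient of $f$ in the fundamental cycle of $u$ has absolute value $|\phi(u)/\phi(f)|$. If $f$ is short, this is zero whp. Now condition on $f$ being long. The variable $N\phi(u)^2$ is uniformly integrable by Lemma~\ref{lem:split}(1). It is bounded away from zero in probability, by \eqref{eq:first} and since the limits of $\frac3N\|\phi_f\|^2$ have mean $1$. The law of $N\phi(f)^2$ is its size-biased version, which is therefore also tight and bounded away from zero. Hence $|\phi(u)/\phi(f)|\in[1/K,K]$ with probability tending to $1$ when $n\to\infty$ and then $K\to\infty$. Markov's inequality over the choice of $f$, together with Lemma~\ref{lem:split}(2), completes the proof. \qed

\end{document}
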